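\documentclass[12pt,reqno]{amsart}

\usepackage[vmargin=1in,hmargin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\SSS}{\mathcal S}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The sharp Weyl law for the Weyl-H\"ormander classes]{The sharp Weyl law for the Weyl-H\"ormander classes by time-frequency shifts}
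\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of negative eigenvalues of a pseudo-differential operator with real Weyl symbol $p\in S(M,g)$ lies between the volumes of the sets $\{p<-ChM\}$ and $\{p<ChM\}$, where $h$ is the Planck function. The H\"ormander metric $g$ is arbitrary and nothing is assumed about the critical points of $p$. This replaces the exponent $\delta<2\gamma/3$ in H\"ormander's 1979 Weyl law by the optimal exponent $\gamma$. For the proof, we test spectral projections on time-frequency shifts adapted to the metric and establish an estimate of Berry-Esseen type for them.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{TS}, Tulovskii and Shubin obtained a Weyl law with remainder for hypoelliptic pseudo-differential operators on $\RR^n$ whose symbols need not have a homogeneous principal part. H\"ormander \cite{H-eig} improved their remainder and extended the result to the general Weyl calculus. His theorem reads as follows. Let $g$ be a H\"ormander metric with Planck function $h$ and let $p\geq1$ be a $g$-admissible weight which belongs to $S(p,g)$. Assume that $h\leq Cp^{-\gamma}$ and $1+|X|\leq Cp(X)^N$ for some $\gamma,N>0$. Let $N(E)$ be the number of eigenvalues of $p^w$ below $E$ and set $V(E):=\vol\{p<E\}$. Then, for every $0<\delta<2\gamma/3$ and all large $E$,
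\begin{equation}\label{hor}
|N(E)-V(E)|\leq C_\delta\big(V(E+E^{1-\delta})-V(E-E^{1-\delta})\big).
\end{equation}
The restriction on $\delta$ comes from the method, in which the spectral projection is approximated by the quantisation of a function of $p$; see \cite{Dencker,Lev} for further developments of it. The harmonic oscillator shows that \eqref{hor} can fail for $\delta>\gamma$.

The optimal remainder is known when there is additional structure. This is the case for elliptic operators with homogeneous or quasi-homogeneous principal symbols \cite{H-spec,HR2}, and for semiclassical operators at non-critical energies \cite{HR1,Ivrii}. Critical energies were treated by Ivrii \cite{Ivrii} by rescaling. The closest result to ours is due to Zielinski \cite{Z}. For semiclassical elliptic differential operators whose coefficients have H\"older continuous second derivatives, he bounds the remainder by a multiple of $\hbar^{-n}$ times the volumes of shells of width $\hbar$ around energies near $E$, with no assumption on the Hessian. For general H\"ormander metrics, the range $2\gamma/3\leq\delta\leq\gamma$ has, to the best of our knowledge, remained open.

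Our main result (Theorem \ref{main}) closes this gap. Denote by $\NN(p^w)$ the number of negative eigenvalues of $p^w$, defined variationally. For every H\"ormander metric $g$, every $g$-admissible weight $M$ and every real $p\in S(M,g)$, we show that
\begin{equation}\label{bracket}
\vol\{p<-ChM\}\leq\NN(p^w)\leq\vol\{p<ChM\}.
\end{equation}
We assume neither ellipticity, nor a condition on the critical points, nor any decay of $h$. There is no constant in front of the volumes and no additive error. When the set on the right is empty, \eqref{bracket} is a form of the sharp G\aa rding inequality. In the situation of \eqref{hor}, it gives (Corollary \ref{cor-hor})
$$
V(E-CE^{1-\gamma})\leq N(E)\leq V(E+CE^{1-\gamma}).
$$
We only consider scalar symbols.

The idea of the proof comes from the work of Pilipovi\'c and Prangoski \cite{PP}. They replace the window of the short-time Fourier transform by a uniformly confined family in the sense of Bony and Lerner \cite{BL}. They then identify this transform with the matrix coefficients of the operator on time-frequency shifts, intertwined with metaplectic operators that come from the metric. In \cite{PP} these coefficients characterise $S(M,g)$. We apply the same tests to a spectral projection, which in general is not in the calculus. We prove that the distribution function of $p^w$ in an adapted wave packet differs from the classical one by at most a constant over the length of the gradient of $p$. This is an estimate of Berry-Esseen type, and the confined windows allow us to integrate it over the phase space. A localisation near one energy surface then turns the resulting error into a shift of the energy.

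Several other ingredients are classical. The passage from short times to spectral information goes back to \cite{H-spec}; we use Esseen's inequality for it. The propagation of wave packets is as in \cite{CR,Tataru}. Our covering of the energy surface follows the decomposition of Fefferman and Phong \cite{FP} and the rescaling in \cite{Ivrii}.

Subsection \ref{technical} contains the facts about symplectic metrics that we need. In Section \ref{packets} we prove the local Weyl law on wave packets, and in Section \ref{local} we carry out the localisation. The main theorem and its consequences are in Section \ref{counting}. The proofs of some technical lemmas are collected in two appendices.

To illustrate the results, let $U$ be any real potential on $\RR^n$ with Lipschitz gradient and $\|U''\|_{L^\infty}\leq\omega^2$, $\omega>0$. Then, for all $\hbar>0$ and $E\in\RR$,
\begin{multline}\label{schr}
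\vol\{|\xi|^2+U(x)<E-C_n\hbar\omega\}\leq(2\pi\hbar)^n\,\NN(-\hbar^2\Delta+U-E)\\
\leq\vol\{|\xi|^2+U(x)<E+C_n\hbar\omega\},
\end{multline}
where $C_n$ depends only on the dimension. Thus the phase space volume determines every eigenvalue to within $C_n\hbar\omega$.

\section{Preliminaries}

Points of $\RR^{2n}$ are written $X=(x,\xi)$, the symplectic form is $[(x,\xi),(y,\eta)]=\xi\cdot y-\eta\cdot x$, and $\vol$ is the Lebesgue measure. The Weyl quantisation is defined by $(a^wu,v)=\int a\,W(u,v)\,dX$ for $u,v\in\SSS=\SSS(\RR^n)$, where
$$
W(u,v)(x,\xi)=\int e^{-2\pi iy\cdot\xi}u(x+y/2)\overline{v(x-y/2)}\,dy.
$$
If $a\in\SSS(\RR^{2n})$, then $a^w$ is of trace class and $\tr a^w=\int a$. The time-frequency shifts are $\pi(x,\xi)u(y)=e^{2\pi i\xi\cdot y}u(y-x)$. On $\SSS$ we use the norms $\|u\|_{(k)}^2:=\sum\|L_1\cdots L_lu\|^2_{L^2}$, where the sum runs over all products of $l\leq k$ of the operators $x_j^w$, $\xi_j^w$.

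For a symmetric operator $A$ with domain $\SSS$, we let $\NN(A)$ be the supremum of the dimensions of the subspaces of $\SSS$ on which $(Au,u)$ is negative definite. If $A$ is bounded from below, $\NN(A-E)$ is the rank of the spectral projection of its Friedrichs extension on $(-\infty,E)$.

Let $g$ be a measurable family of positive-definite quadratic forms on $\RR^{2n}$ and set $g^\sigma_X(T):=\sup_{S\neq0}[T,S]^2/g_X(S)$. It is a \textit{H\"ormander metric} if $g\leq g^\sigma$ and, for some structure constants $C_0,r_0,N_0$,
\begin{gather*}
g_X(X-Y)\leq r_0^2\ \Rightarrow\ (g_X/g_Y)^{\pm1}\leq C_0,\\
(g_X/g_Y)^{\pm1}\leq C_0(1+g_X^\sigma(X-Y))^{N_0}.
\end{gather*}
It is \textit{symplectic} if $g=g^\sigma$. A positive measurable function $M$ is \textit{$g$-admissible} if $M(X)/M(Y)$ satisfies bounds of the same two kinds. The Planck function $h(X):=\sup_{T\neq0}(g_X(T)/g^\sigma_X(T))^{1/2}$ is $g$-admissible. The class $S(M,g)$ consists of the smooth $a$ such that $|a^{(k)}(X;T_1,\ldots,T_k)|\leq C_kM(X)\prod_jg_X(T_j)^{1/2}$ for all $k\geq0$.

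We use the following facts; see \cite[Sections 18.5 and 18.6]{H3} for the first two.
\begin{itemize}
\item[$(a)$] If $a\in S(M_1,g)$ and $b\in S(M_2,g)$, then $a^wb^w=(a\#b)^w$ with $a\#b\in S(M_1M_2,g)$ and $a\#b-ab\in S(hM_1M_2,g)$.
\item[$(b)$] If $a\in S(M,g)$, then $a^w$ is continuous on $\SSS$. When $M=1$, it is bounded on $L^2$.
\item[$(c)$] For every $g$-admissible $M$ there are $e\in S(M,g)$ and $e'\in S(1/M,g)$ with $e\#e'=e'\#e=1$ (Bony and Chemin \cite[Section 6]{BC}; see also \cite[Corollary 2.6.16]{Lerner}).
\end{itemize}
The bounds in the proofs of these facts depend only on $n$, on the constants of the metric and of the weights, and on finitely many seminorms of the given symbols. For the continuity on $\SSS$ they also depend on $g_0$ and $M(0)$.

\subsection{Some technical results about symplectic metrics}\label{technical}

Let $\Gamma$ be a symplectic H\"ormander metric and write $|T|_X:=\Gamma_X(T)^{1/2}$. We denote by $|a|_k(X)$ the norm of the $k$-linear form $a^{(k)}(X)$ with respect to $|\cdot|_X$.

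For each $X$, fix an affine symplectic map $\kappa_X$ with $\kappa_X(0)=X$ which pulls $\Gamma_X$ back to the Euclidean metric. There is a metaplectic operator $\Phi_X$ such that $\Omega_X:=\pi(X)\Phi_X$ satisfies $\Omega_X^*a^w\Omega_X=(a\circ\kappa_X)^w$. To work \textit{in coordinates centred at $X$} means to pull back symbols and metric by $\kappa_X$ and to conjugate operators by $\Omega_X$. This changes neither volumes nor structure constants.

\begin{definition}
A measurable function $\Lambda\geq1$ is a \textit{scale} for $\Gamma$ if, for suitable structure constants,
\begin{equation}\label{scale}
|Y-X|_X\leq r_0\Lambda(X)^{1/2}\ \Rightarrow\ (\Gamma_X/\Gamma_Y)^{\pm1}\leq C_0,\quad(\Lambda(X)/\Lambda(Y))^{\pm1}\leq C_0.
\end{equation}
A real smooth function $q$ is \textit{tame} if $|q|_1\leq A_1\Lambda^{1/2}$ and $|q|_k\leq A_k$ for all $k\geq2$.
\end{definition}

The following lemma is essentially known (cf. \cite[Section 2.2]{Lerner}). It is proved, together with the other lemmas of this subsection, in Appendix \ref{appA}.

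\begin{lemma}\label{mean}
For every H\"ormander metric $g$ there is a symplectic H\"ormander metric $\Gamma$ such that $g\leq h\Gamma$ and $1/h$ is a scale for $\Gamma$. Its constants depend only on those of $g$. In particular, the real elements of $S(1/h,g)$ are tame.
\end{lemma}

From now on we fix $\Gamma$ and $\Lambda$. The \textit{data} are $n$, the structure constants, and the constants $A_k$ of the given symbol; only finitely many $A_k$ are used. The constants $C$, $c$, $N$, and those implicit in $\lesssim$ and $\approx$, depend only on the data (and on the order of a derivative, when there is one).

Set $m_X(Y):=1+|Y-X|_Y$. We write $a=O_X(\tau)$ if, for some $N$, we have $|a|_k\lesssim\tau m_X^N$ for all $k\geq0$.

\begin{lemma}\label{OX}${}$
\begin{itemize}
\item[$(i)$] The weights $m_X$ are $\Gamma$-admissible, uniformly in $X$. Each of $m_X(Y)$ and $1+|Y-X|_X$ is bounded by a constant times a power of the other.
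\item[$(ii)$] Let $l\in\{1,2\}$. If $|a|_k\lesssim\tau m_X^N$ for $k\geq l$ and $|a|_k(X)\lesssim\tau$ for $k<l$, then $a=O_X(\tau)$.
\item[$(iii)$] If $a=O_X(\tau)$ and $b=O_X(\tau')$, then $ab$ and $a\#b$ are $O_X(\tau\tau')$. In any affine symplectic coordinates in which $X=0$ and $\Gamma_X$ is within a factor $C_0$ of the Euclidean metric, $\tau^{-1}a^w$ belongs to a fixed equicontinuous set of operators on $\SSS$.
\end{itemize}
\end{lemma}

In particular, if $q$ is tame and $\ell_X$ is its Taylor polynomial of order one at $X$, then
\begin{equation}\label{taylor}
q-\ell_X=O_X(1),\qquad q-q(X)=O_X(1+|q|_1(X)).
\end{equation}
We also need a version of the sharp G\aa rding inequality and a compactness statement.

\begin{lemma}\label{garding}
If $d\geq0$ is tame, then $d^w\geq-C$ on $\SSS$.
\end{lemma}

\begin{lemma}\label{bounded}
Let $p$ be tame. There is $C$ such that the following hold for all $E\in\RR$.
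\begin{itemize}
\item[$(i)$] If $\vol\{p<E+C\}<\infty$, then $\{p\leq E\}$ is bounded.
\item[$(ii)$] If $\NN(p^w-E)<\infty$, then $\{p\leq E-C\}$ is bounded.
\end{itemize}
\end{lemma}

\section{Spectral projections and time-frequency shifts}\label{packets}

\subsection{Confined windows and traces}

There is a measurable family $\varphi_X$, $X\in\RR^{2n}$, of non-negative smooth functions such that
$$
\supp\varphi_X\subseteq\{Y\,|\,|Y-X|_X\leq r_0\},\qquad|\varphi_X|_k\lesssim1,\qquad\int\varphi_X(Y)\,dX=1;
$$
see \cite[Theorem 3.1.3]{BL} or \cite[Section 3.1]{PP}. We measure an operator $A:\SSS\to\SSS'$ at the point $X$ by
$$
\|A\|_X:=\sup\big\{|(A\Omega_Xu,\Omega_Xv)|\ \big|\ \|u\|_{(k_0)}\leq1,\ \|v\|_{(k_0)}\leq1\big\}.
$$
Here $k_0$ is a large integer which depends only on the data. We increase it finitely many times below.

\begin{proposition}\label{traces}
Assume that $|b|_k\lesssim1$ for all $k\geq0$.
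\begin{itemize}
\item[$(i)$] If $A$ is of trace class, then $\tr(b^wA)=\lim_{R\to\infty}\int_{|X|\leq R}\tr((b\varphi_X)^wA)\,dX$.
\item[$(ii)$] If $A$ is bounded on $L^2$ and $f\in L^\infty(\RR^{2n})$, then
$$
\Big|\tr((b\varphi_X)^wA)-\int b\varphi_Xf\,dY\Big|\lesssim\|A-f^w\|_X.
$$
\item[$(iii)$] If $r=O_X(\tau)$, then the trace norm of $(r\varphi_X)^w$ is $\lesssim\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
The symbols $b\int_{|X|\leq R}\varphi_X\,dX$ are bounded in $S(1,\Gamma)$ and tend to $b$ pointwise. Their quantisations are therefore uniformly bounded and tend to $b^w$ weakly, which gives $(i)$.

In coordinates centred at $X$, the functions $b\varphi_X$ and $\tau^{-1}r\varphi_X$ lie in a fixed bounded subset of $\SSS(\RR^{2n})$. Let $\phi$ be in this set, let $\chi$ be the standard Gaussian with $\|\chi\|_{L^2}=1$, and put $\chi_Y:=\pi(Y)\chi$. The identity on which \cite[Section 5.2]{PP} is based says that $k(Y,Z):=(\phi^w\chi_Y,\chi_Z)$ satisfies
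$$
|k(Y,Z)|=\Big|\int e^{-2\pi i[Z-Y,T]}\phi(T)\,W(\chi,\chi)\Big(T-\frac{Y+Z}{2}\Big)dT\Big|.
$$
Hence $k$ decreases rapidly in $(Y,Z)$, uniformly in $\phi$. The reproducing formula gives
$$
\phi^w=\iint k(Y,Z)\,(\,\cdot\,,\chi_Y)\chi_Z\,dYdZ,\qquad\phi=\iint k(Y,Z)\,W(\chi_Z,\chi_Y)\,dYdZ.
$$
The first formula proves $(iii)$. Together they yield
$$
\tr(\phi^wA)-\int\phi f=\iint k(Y,Z)\,((A-f^w)\chi_Z,\chi_Y)\,dYdZ.
$$
Since $\|\chi_Y\|_{(k_0)}$ grows polynomially in $Y$, this proves $(ii)$.
\end{proof}

\subsection{A local Weyl law}

We need the following standard propagation estimate (cf. \cite{CR,Tataru}). A proof is in Appendix \ref{appB}.

\begin{lemma}\label{propagation}
Let $\tilde q$ be the sum of a real linear form and a real function in $\mathcal C_c^\infty(\RR^{2n})$, and assume that $|\partial^\alpha\tilde q|\lesssim1$ for $|\alpha|\geq2$. Let $X_t$ solve $\dot X_t=(\partial_\xi\tilde q,-\partial_x\tilde q)(X_t)$, $X_0=0$. Then $U(t):=e^{-2\pi it\tilde q^w}$ preserves $\SSS$ and
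$$
\|\pi(X_t)^{-1}U(t)u\|_{(k)}\lesssim\|u\|_{(k)},\qquad|t|\leq1,\ k\geq0.
$$
\end{lemma}

Let $H_s$ be the indicator function of $(-\infty,s)$. The next result is the analytic core of the article.

\begin{theorem}\label{BE}
Let $q$ be tame, let $Q$ be any self-adjoint extension of $q^w|_{\SSS}$, and set $\sigma(X):=1+|q|_1(X)$. For all $X\in\RR^{2n}$ and $s\in\RR$,
\begin{equation}\label{BE1}
\|H_s(Q)-(H_s\circ q)^w\|_X\lesssim\frac1{\sigma(X)}\Big(1+\frac{|q(X)-s|}{\sigma(X)}\Big)^{-2}.
\end{equation}
If $q-q(X)=O_X(\tau)$ and $s\neq q(X)$, then also
\begin{equation}\label{BE2}
\|H_s(Q)-(H_s\circ q)^w\|_X\lesssim\tau^4|q(X)-s|^{-4}.
\end{equation}
\end{theorem}

\begin{proof}
We work in coordinates centred at $X$ and subtract a constant so that $q(0)=0$. Put $\sigma:=\sigma(X)$, $\ell(Y):=q'(0)Y$ and $L:=\ell^w$. In what follows, $u$ and $v$ have norm at most $1$ in $\|\cdot\|_{(k)}$ for a sufficiently large $k$.

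If $s<0$, then $0\leq H_s(y)\leq(y/s)^4$. Consequently,
$$
|(H_s(Q)u,v)|\leq s^{-4}\|Q^4u\|_{L^2},\qquad|((H_s\circ q)^wu,v)|\leq s^{-4}\int q^4|W(u,v)|\,dY.
$$
Lemma \ref{OX} now gives \eqref{BE2}. If $s>0$, we argue in the same way with $1-H_s$.

We turn to \eqref{BE1}, and first show that
\begin{equation}\label{unif}
|((H_s(Q)-H_s(L))u,v)|\lesssim1/\sigma,\qquad s\in\RR.
\end{equation}
We may assume that $\sigma$ is large and, by polarisation, that $u=v$. We make the following

\medskip
\noindent\textbf{Claim.} There is $T>0$, depending only on the data, such that
$$
|((e^{-2\pi itQ}-e^{-2\pi itL})u,u)|\lesssim|t|(1+\sigma|t|)^{-2},\qquad|t|\leq T.
$$

\noindent Its proof is given at the end. Let $\mu_Q$ and $\mu_L$ be the spectral measures of $Q$ and $L$ in the vector $u$. They are positive and have the same mass. The measure $\mu_L$ is the image of $W(u,u)\,dY$ under $\ell$, so it has a density which is $\lesssim1/\sigma$. Esseen's inequality \cite[Section XVI.3]{Feller} states that, if $\mu_L$ has density at most $m$, then with an absolute constant $C$
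$$
\sup_s|(\mu_Q-\mu_L)(-\infty,s)|\leq C\int_{-T}^T\frac{|\widehat\mu_Q(t)-\widehat\mu_L(t)|}{|t|}\,dt+\frac{Cm}{T}.
$$
By the Claim, the right-hand side is $\lesssim1/\sigma$. This proves \eqref{unif}.

Next, let $s\leq-\sigma$ and put $F(y):=\sigma^2y^{-2}H_s(y)$. Then
$$
F=\sigma^2s^{-2}H_s+2\sigma^2\int_{-\infty}^sy^{-3}H_y\,dy,
$$
so \eqref{unif} gives $|((F(Q)-F(L))u,v)|\lesssim\sigma/s^2$. Set $u_Q:=\sigma^{-1}Qu$ and $u_L:=\sigma^{-1}Lu$, and likewise for $v$. By \eqref{taylor}, these vectors are bounded in any given Schwartz norm if $k$ is large enough, and $\|u_Q-u_L\|_{L^2}\lesssim1/\sigma$. Since $|F|\leq\sigma^2/s^2$,
\begin{align*}
(H_s(Q)u,v)=(F(Q)u_Q,v_Q)&=(F(L)u_L,v_L)+O(\sigma/s^2)\\
&=(H_s(L)u,v)+O(\sigma/s^2).
\end{align*}
For $s\geq\sigma$, the same argument applies to $1-H_s$. Thus $\|H_s(Q)-H_s(L)\|_X$ is bounded by the right-hand side of \eqref{BE1}.

Now $H_s(L)=(H_s\circ\ell)^w$. By \eqref{taylor}, the functions $H_s\circ\ell$ and $H_s\circ q$ agree outside the set $\{|\ell(Y)-s|\leq C(1+|Y|)^N\}$. On this set, $1+|s|/\sigma\lesssim(1+|Y|)^{N+1}$. Its intersection with a ball $\{|Y|\leq R\}$, $R\geq1$, has volume $\lesssim R^{2n+N}/\sigma$. As $W(u,v)$ decreases rapidly, its integral in absolute value over this set is also bounded by the right-hand side of \eqref{BE1}. This proves \eqref{BE1}.

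It remains to prove the Claim. Since $\sigma\lesssim\Lambda(X)^{1/2}$, we can choose $R=c\sigma$ with $2R\leq r_0\Lambda(X)^{1/2}$; as $\sigma$ is large, $R\geq1$. Take a real $\psi\in\mathcal C_c^\infty(\{|Y|<2\})$ which equals $1$ for $|Y|\leq1$, and set
$$
r(Y):=\psi(Y/R)(q-\ell)(Y),\qquad\tilde q:=\ell+r.
$$
By \eqref{scale}, $\Gamma_Y$ is within a factor $C_0$ of the Euclidean metric for $|Y|\leq2R$. Hence $|\partial^\alpha r(Y)|\lesssim(1+|Y|)^{\max\{2-|\alpha|,0\}}$, and Lemma \ref{propagation} applies to $\tilde q$. The velocity $V_0:=\dot X_0$ has length $\sigma-1$, and $|X_t-tV_0|\lesssim\sigma t^2$ for $|t|\leq1$. We fix $T\leq1$ so small that
$$
|X_t|\leq R/2,\qquad|X_t-tV_0|\leq|tV_0|/2,\qquad|t|\leq T.
$$

The symbol $q-\tilde q$ is $O_0(1)$. On its support, $|Y-X_t|\geq|Y|/2\geq R/2$. By Lemma \ref{OX} $(i)$, it is therefore $O_{X_t}(\sigma^{-2})$. Lemmas \ref{OX} $(iii)$ and \ref{propagation} give $\|(q-\tilde q)^wU(t)u\|_{L^2}\lesssim\sigma^{-2}$, and Duhamel's formula yields
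$$
\|e^{-2\pi itQ}u-U(t)u\|_{L^2}\lesssim|t|\sigma^{-2}\lesssim|t|(1+\sigma|t|)^{-2},\qquad|t|\leq T.
$$
A second application of Duhamel's formula gives
$$
((U(t)-e^{-2\pi itL})u,u)=-2\pi i\int_0^t\big(r^we^{-2\pi it'L}u,\,U(t'-t)u\big)\,dt'.
$$
Up to a constant of modulus $1$, $e^{-2\pi it'L}$ equals $\pi(t'V_0)$. By the bounds on $r$ and Lemma \ref{propagation}, the integrand therefore has the form
$$
(1+\sigma|t|)^2\big(\pi(t'V_0)w_1,\ \pi(X_{t'-t})w_2\big),
$$
where $w_1$ and $w_2$ are bounded in any given Schwartz norm if $k$ is large enough. Since $|t'V_0-X_{t'-t}|\geq|tV_0|/2$, the inner product is $\lesssim(1+\sigma|t|)^{-4}$. The Claim follows.
\end{proof}

\section{Localisation near an energy surface}\label{local}

The bound \eqref{BE1} has tails, and its integral over the phase space may be infinite. In this section we modify the symbol and insert a cut-off, so that the total error is controlled by one energy surface. We begin with an elementary estimate.

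\begin{lemma}\label{slab}
Let $K,C_1\geq1$ and $0<\varepsilon\leq1/(40C_1)$. Let $a$ be a real smooth function on $\RR^{2n}$ with $a(0)=0$, set $\lambda:=K+|a'(0)|^2$, and assume that $|a''|\leq C_1$ on the ball $\{|Y|\leq10\varepsilon\sqrt\lambda\}$. Then $|a'-a'(0)|\leq\sqrt\lambda/4$ on this ball. If $\lambda>2K$ and the first axis points along $a'(0)$, then $\sqrt\lambda/4\leq\partial_1a\leq2\sqrt\lambda$ there. In all cases,
$$
\vol\{Y\,|\,|Y|\leq\varepsilon\sqrt\lambda,\ |a(Y)|\leq K/2\}\geq c(n,\varepsilon)\,K\lambda^{n-1}.
$$
\end{lemma}

\begin{proof}
The bounds on $a'$ are immediate. If $\lambda\leq2K$, then $|a|\leq K/2$ on the whole ball of radius $\varepsilon\sqrt\lambda$. Let $\lambda>2K$ and write $Y=(Y_1,Y')$. For $|Y'|\leq\varepsilon\sqrt\lambda/4$ we have $|a(0,Y')|\leq\sqrt\lambda|Y'|/4$. Hence $a(\cdot,Y')$ vanishes at a point with $|Y_1|\leq|Y'|$, and $|a|\leq K/2$ within distance $\varepsilon K/(4\sqrt\lambda)$ of that point. Now integrate in $Y'$.
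\end{proof}

For the rest of this section, $p$ is tame and satisfies $|p|\leq A_0\Lambda$; the constant $A_0$ is added to the data. Let $K\geq1$ and $E_0\in\RR$ satisfy $|E_0|\geq K/4$. We set $a:=p-E_0$ and assume that $Z:=\{a=0\}$ is compact (it may be empty). \textit{No constant below depends on $K$ or $E_0$.}

Define
$$
\lambda(X):=K+|a|_1(X)^2,\qquad B(X,t):=\{Y\,|\,|Y-X|_X\leq t\lambda(X)^{1/2}\}.
$$
On $Z$ we have $K\leq4|p|\lesssim\Lambda$, and so $\lambda\lesssim\Lambda$. We can therefore fix $\varepsilon>0$, depending only on the data, with the following property. For $X\in Z$, the conclusion of \eqref{scale} holds on $B(X,10\varepsilon)$, and Lemma \ref{slab} applies in coordinates centred at $X$. In particular, on $B(X,10\varepsilon)$,
\begin{equation}\label{comp}
\Gamma_Y\approx\Gamma_X,\qquad\lambda(Y)\approx\lambda(X),\qquad|a|_k\lesssim\lambda(X)^{\max\{1-k/2,0\}},\quad k\geq0.
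\end{equation}

Choose a maximal family of points $X_j\in Z$ for which the balls $B(X_j,c\varepsilon)$ are disjoint; it is finite. Write $\lambda_j:=\lambda(X_j)$ and $B_j(t):=B(X_j,t\varepsilon)$. If $c$ is small, \eqref{comp} shows that the balls $B_j(1)$ cover $Z$. By comparing volumes, it also shows that the balls $B_j(10)$ have bounded overlap. All errors will be measured by
$$
\EE:=\sum_j\lambda_j^{n-1}.
$$

Let $\theta_j$ be a rescaled bump function with values in $[0,1]$, equal to $1$ on $B_j(2)$ and supported in $B_j(3)$. Then $\theta:=1-\prod_j(1-\theta_j)$ equals $1$ on $\bigcup_jB_j(2)$, and $|\theta|_k\lesssim\lambda_j^{-k/2}$ on $B_j(10)$. We define
$$
q:=\begin{cases}\theta^4a&\text{on }\{a\geq0\},\\ a&\text{on }\{a\leq0\},\end{cases}\qquad\qquad
\beta:=\begin{cases}0&\text{on }\{a\geq0\},\\ 1-\theta&\text{on }\{a\leq0\}.\end{cases}
$$
Both are smooth, since $\theta=1$ near $Z$. Far from $Z$, the symbol $q$ is constant on the positive side, while $1-\beta^2$ vanishes on the negative side. Finally, set
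$$
f:=\frac4K\int_{-3K/4}^{-K/2}H_s\,ds,\qquad G:=(1-\beta^2)(1-f\circ q).
$$
Thus $0\leq f\leq1$, $f=1$ on $(-\infty,-3K/4]$, and $f=0$ on $[-K/2,\infty)$.

\begin{proposition}\label{errors}
If $K$ is large enough, depending only on the data, the following hold.
\begin{itemize}
\item[$(i)$] The symbol $q$ is tame, $|\beta|_k\lesssim1$ for all $k$, and $a^w\geq q^w-C$.
\item[$(ii)$] There is a set $\mathcal A\subseteq\{a<K\}$ such that $\vol\mathcal A\geq cK\EE$ and $G=1$ on $\mathcal A\cup\{a\geq K\}$.
\item[$(iii)$] The trace norm of $(\beta\#\beta-\beta^2)^w$ is $\lesssim\EE$.
\item[$(iv)$] Let $Q$ be a self-adjoint extension of $q^w|_\SSS$ and put $\phi_X:=(1-\beta^2)\varphi_X$. Then
$$
\int e(X)\,dX\lesssim\EE,\qquad\text{where}\quad e(X):=\Big|\tr(\phi_X^wf(Q))-\int\phi_X\,(f\circ q)\,dY\Big|.
$$
\end{itemize}
\end{proposition}

\begin{proof}
The bounds on $q$ and $\beta$ follow from \eqref{comp} and the Leibniz rule. The symbol $a-q$ is tame and non-negative, so Lemma \ref{garding} completes the proof of $(i)$. For $(ii)$, take $\mathcal A:=\{|a|\leq K/2\}\cap\bigcup_jB_j(1)$ and use Lemma \ref{slab} and the bounded overlap.

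Before treating $(iii)$ and $(iv)$, we examine the \textit{far region} $\mathcal F:=\RR^{2n}\setminus\bigcup_jB_j(5)$. If $Z$ is empty, both statements are trivial, so assume that it is not. For $X\in\mathcal F$, set
$$
D(X):=\min_j|X-X_j|_{X_j},\qquad D_0(X):=\inf\{|Y-X|_X\,|\,Y\in\supp\theta\}.
$$
If $Y\in B_j(3)$, then \eqref{comp} and temperance give
$$
|X-X_j|_{X_j}\leq\tfrac52|X-Y|_{X_j}\lesssim|X-Y|_Y\lesssim(1+|X-Y|_X)^N.
$$
Hence $D\lesssim(1+D_0)^N$. Since $D\geq5\varepsilon\sqrt K$, we have $D_0>r_0$ when $K$ is large. On the ball $\{|Y-X|_X<D_0(X)\}$, the function $\theta$ vanishes and $a$ has constant sign. There $\beta$ is constant, and $q=0$ if $a(X)>0$. By Lemma \ref{OX} $(i)$ and $(ii)$, we conclude that for $X\in\mathcal F$
\begin{equation}\label{far}
\beta-\beta(X)=O_X(D(X)^{-2n-2}),\qquad q=O_X(D(X)^{-2n-2})\ \text{ if }a(X)>0.
\end{equation}
Moreover,
\begin{equation}\label{farint}
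\int_{\mathcal F}D^{-2n-2}\,dX\leq\sum_j\int_{|Y|\geq5\varepsilon\sqrt{\lambda_j}}|Y|^{-2n-2}\,dY\lesssim\sum_j\lambda_j^{-1}\leq\EE.
\end{equation}

We now prove $(iii)$. The symbol $r:=\beta\#\beta-\beta^2$ does not change when a constant is subtracted from $\beta$. Hence $\beta-\beta(X)=O_X(\tau)$ implies $r=O_X(\tau^2)$. For $X\in B_j(5)$ we can take $\tau=\lambda_j^{-1/2}$ by Lemma \ref{OX} $(ii)$. Indeed, for $k\geq1$ we have $|\beta|_k\lesssim\lambda_j^{-1/2}$ on $B_j(10)$, while outside this ball $|\beta|_k(Y)\lesssim1\lesssim\lambda_j^{-1/2}|Y-X|_X$. On $\mathcal F$ we use \eqref{far}. Since $r=\int r\varphi_X\,dX$ and $\vol B_j(5)\approx\lambda_j^n$, Proposition \ref{traces} $(iii)$ and \eqref{farint} give $(iii)$.

To prove $(iv)$, note that Proposition \ref{traces} $(ii)$ yields
\begin{equation}\label{avg}
e(X)\lesssim\frac4K\int_{-3K/4}^{-K/2}\|H_s(Q)-(H_s\circ q)^w\|_X\,ds,
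\end{equation}
where the integrand may be replaced by either bound from Theorem \ref{BE}. We distinguish four cases.

\underline{Case 1: $X\in\mathcal F$.} If $a(X)<0$, then $\beta=1$ on $\supp\varphi_X$ and $e(X)=0$. If $a(X)>0$, then \eqref{BE2} and \eqref{far} give $e(X)\lesssim D(X)^{-2n-2}$. By \eqref{farint}, this case contributes $\lesssim\EE$.

In the remaining cases $X\in B_j(5)$ for some $j$. It suffices to show that each $j$ contributes $\lesssim\lambda_j^{n-1}$.

\underline{Case 2: $\lambda_j\leq2K$.} The integral over $s\in\RR$ of the right-hand side of \eqref{BE1} equals $2$. Hence $e(X)\lesssim1/K$, and the contribution is $\lesssim\lambda_j^n/K\lesssim\lambda_j^{n-1}$.

\underline{Case 3: $\lambda_j>2K$, and $a(X)\leq0$ or $X\in\bigcup_iB_i(2)$.} Here $q(X)=a(X)$ and $q'(X)=a'(X)$, so $\sigma(X)\approx\sqrt{\lambda_j}$. Use the coordinates of Lemma \ref{slab} at $X_j$, in which $\partial_1a\approx\sqrt{\lambda_j}$. For fixed $s$ and $Y'$, the integral in $Y_1$ of the right-hand side of \eqref{BE1} is $\lesssim\lambda_j^{-1/2}$. The variable $Y'$ ranges over a set of volume $\lesssim\lambda_j^{n-1/2}$. The contribution is again $\lesssim\lambda_j^{n-1}$.

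\underline{Case 4: $\lambda_j>2K$, $a(X)>0$ and $X\notin\bigcup_iB_i(2)$.} Write $\lambda:=\lambda_j$. Since the balls $B_i(1)$ cover $Z$, \eqref{comp} shows that there is a ball $B':=\{|Y-X|_X\leq c\sqrt\lambda\}\subseteq B_j(10)$ which does not meet $Z$. Thus $a>0$ on $B'$. As $\partial_1a\approx\sqrt\lambda$, it follows that $a(X)\gtrsim\lambda$. For the values of $s$ in \eqref{avg}, we obtain
\begin{equation}\label{gap}
q(X)-s\gtrsim1+\lambda\,\theta(X)^4.
\end{equation}
Put $\vartheta:=\theta(X)+\lambda^{-1/2}$ and $\tau:=\lambda^{1/2}\vartheta^3$. On $B'$ we have $\theta\lesssim\vartheta m_X$. For $k\geq1$, this gives $|\theta^4|_k\lesssim\lambda^{-1/2}\vartheta^3m_X^3$, and then \eqref{comp} gives $|q|_k\lesssim\tau m_X^3$ on $B'$. Outside $B'$, we use \eqref{taylor} and
$$
\sigma(X)/\tau\lesssim\vartheta^{-3}\leq\lambda^{3/2}\lesssim|Y-X|_X^3.
$$
It follows from Lemma \ref{OX} that $q-q(X)=O_X(\tau)$. With $y:=\lambda^{1/4}\theta(X)$, \eqref{gap} yields
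$$
\frac{\tau}{q(X)-s}\lesssim\lambda^{-1/4}\frac{y^3}{1+y^4}+\lambda^{-1}\lesssim\lambda^{-1/4}.
$$
By \eqref{BE2}, $e(X)\lesssim\lambda^{-1}$, and the contribution is $\lesssim\lambda_j^{n-1}$.
\end{proof}

\section{Counting eigenvalues}\label{counting}

\subsection{The Weyl law for tame symbols}

We first prove the result for tame symbols. Notice that they need no gain from derivatives of order higher than two, and that the estimate is uniform in the energy.

\begin{theorem}\label{tame}
Let $\Gamma$ be a symplectic H\"ormander metric with scale $\Lambda$, and let $p$ be tame with $|p|\leq A_0\Lambda$. There is $C$, depending only on the data, such that
$$
\vol\{p<E-C\}\leq\NN(p^w-E)\leq\vol\{p<E+C\},\qquad E\in\RR.
$$
Infinite values are allowed.
\end{theorem}

\begin{proof}
Let $K_1$ be a large constant depending only on the data. We prove the theorem with $C=4K_1$.

\textit{The upper bound.} For at least one $K\in\{K_1,2K_1\}$, the number $E_0:=E+K$ satisfies $|E_0|\geq K/4$. We may assume that $\vol\{p<E+2K\}<\infty$. By Lemma \ref{bounded} $(i)$, the set $\{p\leq E_0\}$ is then bounded. We apply Section \ref{local} to $a=p-E_0$. The symbols $q$ and $\beta$ have compact support. Hence $Q=q^w$ is compact and self-adjoint, and $F:=f(Q)$ has finite rank. Proposition \ref{errors} $(i)$ gives
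$$
p^w-E=a^w+K\geq q^w+3K/4
$$
when $K_1$ is large. Therefore $\NN(p^w-E)\leq\tr F$.

Since $1-F\geq0$, we have $\tr(\beta^w(1-F)\beta^w)\geq0$. By Proposition \ref{errors} $(iii)$,
\begin{equation}\label{onesided}
\tr\big((\beta^2)^w(1-F)\big)\geq-C'\EE.
\end{equation}
In other words, $\tr((\beta^2)^wF)\leq\int\beta^2+C'\EE$. Propositions \ref{traces} $(i)$ and \ref{errors} $(iv)$ give
$$
\tr\big((1-\beta^2)^wF\big)\leq\int(1-\beta^2)(f\circ q)\,dY+C'\EE.
$$
We add these two inequalities and use Proposition \ref{errors} $(ii)$:
$$
\tr F\leq\int(1-G)\,dY+2C'\EE\leq\vol\{a<K\}-cK\EE+2C'\EE.
$$
If $cK_1\geq2C'$, the right-hand side is at most $\vol\{p<E+2K\}$.

\textit{The lower bound.} We may assume that $\NN(p^w-E)<\infty$. Choose $K\in\{K_1,2K_1\}$ so that $E_0:=K-E$ satisfies $|E_0|\geq K/4$. We apply Section \ref{local} to $-p$, that is, to $a=E-K-p$. By Lemma \ref{bounded} $(ii)$, the set $\{a\geq0\}$ is bounded. Hence $1-\beta$ has compact support and $q$ is bounded from above. By Lemma \ref{garding}, $-q^w$ is bounded from below. Let $-Q$ be its Friedrichs extension and put $F:=f(Q)$. Now
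$$
p^w-E=-a^w-K\leq-q^w-3K/4,
$$
so $\NN(p^w-E)$ is at least the rank of the spectral projection of $Q$ on $(-3K/4,\infty)$. Consequently, $1-F$ has finite rank and $\NN(p^w-E)\geq\tr(1-F)$.

The inequality \eqref{onesided} holds for the same reason as before. Since $\tr\phi_X^w=\int\phi_X$, the quantity $e(X)$ is unchanged when $f$ is replaced by $1-f$. Therefore
$$
\tr\big((1-\beta^2)^w(1-F)\big)\geq\int G\,dY-C'\EE.
$$
Adding \eqref{onesided} and using Proposition \ref{errors} $(ii)$, we obtain
$$
\tr(1-F)\geq\vol\{a\geq K\}+cK\EE-2C'\EE\geq\vol\{p\leq E-2K\}.\qedhere
$$
\end{proof}

\subsection{The Weyl law for $S(M,g)$}

We can now prove the main result.

\begin{theorem}\label{main}
Let $g$ be a H\"ormander metric on $\RR^{2n}$ with Planck function $h$, let $M$ be a $g$-admissible weight, and let $p\in S(M,g)$ be real. Then
$$
\vol\{p<-ChM\}\leq\NN(p^w)\leq\vol\{p<ChM\}.
$$
The constant $C$ depends only on $n$, on the constants of $g$ and $M$, and on finitely many seminorms of $p$.
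\end{theorem}

\begin{proof}
By fact $(c)$, there are $e\in S((hM)^{-1/2},g)$ and $e'\in S((hM)^{1/2},g)$ with $e\#e'=e'\#e=1$. The symbol $\tilde p:=\overline e\#p\#e$ belongs to $S(1/h,g)$. It is real because $\tilde p^w$ is symmetric. Since $e^w$ is a bijection of $\SSS$, we have $\NN(\tilde p^w)=\NN(p^w)$. Lemma \ref{mean} and Theorem \ref{tame} give
$$
\vol\{\tilde p<-C_1\}\leq\NN(p^w)\leq\vol\{\tilde p<C_1\}.
$$
By fact $(a)$, we have $|\tilde p-|e|^2p|\leq C_2$ and $|ee'-1|\leq C_2h$. The second bound shows that $|e|^2\geq c/(hM)$ wherever $h\leq1/(2C_2)$.

Suppose that $|p(X)|\geq Ch(X)M(X)$ with $C$ large. Since $|p|\lesssim M$, this forces $h(X)\leq1/(2C_2)$. Then $|e(X)|^2|p(X)|\geq cC>C_1+C_2$. So $\tilde p(X)$ has the sign of $p(X)$, and $|\tilde p(X)|>C_1$. This proves that $\{p<-ChM\}\subseteq\{\tilde p<-C_1\}$ and $\{\tilde p<C_1\}\subseteq\{p<ChM\}$.
\end{proof}

\subsection{Examples and consequences of Theorems \ref{tame} and \ref{main}}

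We start with the optimal form of \eqref{hor}.

\begin{corollary}\label{cor-hor}
Let $p\geq1$ be a $g$-admissible weight such that $p\in S(p,g)$ and $p(X)\to\infty$ as $|X|\to\infty$. Assume that $hp^\gamma$ is bounded for some $\gamma>0$. Set $N(E):=\NN(p^w-E)$ and $V(E):=\vol\{p<E\}$. Then there is $C$ such that, for all large $E$,
$$
V(E-CE^{1-\gamma})\leq N(E)\leq V(E+CE^{1-\gamma}).
$$
In particular, \eqref{hor} holds for all $\delta<\gamma$, with $C_\delta=1$.
\end{corollary}

\begin{proof}
The weights $M=p+E$, $E\geq1$, are uniformly $g$-admissible, and $p-E$ is bounded in $S(p+E,g)$. We apply Theorem \ref{main} and note that $hM\lesssim p^{-\gamma}(p+E)$. For suitable constants $C'$, $R$ and all large $E$,
\begin{align*}
\{p-E<ChM\}&\subseteq\{p<E+C'E^{1-\gamma}\},\\
\{p-E<-ChM\}&\supseteq\{R\leq p<E-C'E^{1-\gamma}\}.
\end{align*}
This gives the upper bound, and also $N(E)\geq V(E-C'E^{1-\gamma})-V(R)$.

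It remains to absorb the constant $V(R)$. Let $K\geq1$ be fixed and put $E_1:=E-(C'+K)E^{1-\gamma}$. For large $E$, we have $E_1\geq E/2$, $K\leq E^\gamma$, and there is a point $X$ with $p(X)=E_1$. Take $\Gamma$ from Lemma \ref{mean} and coordinates centred at $X$. Since $E^\gamma\lesssim1/h(X)$, the function $a:=E^{\gamma-1}(p-E_1)$ satisfies
$$
K+|a'(0)|^2\lesssim1/h(X),\qquad|a''(Y)|\lesssim1\quad\text{for }|Y|\leq c\,h(X)^{-1/2}.
$$
Lemma \ref{slab} gives $\vol\{|p-E_1|\leq KE^{1-\gamma}/2\}\geq c'K$, with $c'$ independent of $K$ and $E$. If $c'K\geq V(R)$, the lower bound follows with $C=C'+2K$.
\end{proof}

\begin{example}
Let $p\geq1$ tend to infinity and satisfy $|\partial^\alpha p|\leq C_\alpha p^{1-\rho|\alpha|}$ for some $\rho>0$ and all $\alpha$. The function $p^\rho$ is Lipschitz. Hence $g=p^{-2\rho}|dX|^2$ is a H\"ormander metric, $p$ is $g$-admissible and $h=p^{-2\rho}$. Corollary \ref{cor-hor} applies with $\gamma=2\rho$, whereas \eqref{hor} requires $\delta<4\rho/3$.
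\end{example}

\begin{remark}
The width $E^{1-\gamma}$ cannot be replaced by $o(E^{1-\gamma})$. Take $p=1+\pi|X|^2$ in the example, so that $\rho=1/2$ and $\gamma=1$. The function $N$ jumps by an amount of order $E^{n-1}$ at each eigenvalue, while $V(E+\eta)-V(E-\eta)\lesssim\eta E^{n-1}$ for $0<\eta\leq1$.
\end{remark}

We finish with semiclassical operators. For a real function $p$, we denote by $p^*(t):=\inf\{E\,|\,\vol\{p<E\}\geq t\}$ its increasing rearrangement. For a symmetric operator $P$ on $\SSS$, we denote by $E_k(P):=\inf\{E\,|\,\NN(P-E)\geq k\}$ its $k$-th min-max value.

\begin{corollary}\label{semi}${}$
\begin{itemize}
\item[$(i)$] Let $p$ be real and smooth, with $\partial^\alpha p\in L^\infty(\RR^{2n})$ for $|\alpha|\geq2$, and let $P_\hbar:=p(x,2\pi\hbar\xi)^w$. There is $C$ such that, for $0<\hbar\leq1$ and $E\in\RR$,
$$
\vol\{p<E-C\hbar\}\leq(2\pi\hbar)^n\NN(P_\hbar-E)\leq\vol\{p<E+C\hbar\}.
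$$
Consequently, for every $k\geq1$,
$$
p^*((2\pi\hbar)^nk)-C\hbar\leq E_k(P_\hbar)\leq p^*((2\pi\hbar)^nk)+C\hbar.
$$
\item[$(ii)$] The inequalities \eqref{schr} hold for every real $U$ with Lipschitz gradient and $\|U''\|_{L^\infty}\leq\omega^2$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\Gamma$ be the Euclidean metric and let $\tilde p$ be real with bounded derivatives of order at least $2$. By Taylor's formula, $\Lambda:=1+|\tilde p|+|\tilde p'|^2$ is a scale for $\Gamma$, so Theorem \ref{tame} applies to $\tilde p$. For $(i)$, take $\tilde p(X):=\hbar^{-1}p(\sqrt{2\pi\hbar}\,X)$. A dilation shows that $\hbar\tilde p^w$ is unitarily equivalent to $P_\hbar$.

For $(ii)$, the substitution $x=\sqrt{\hbar/\omega}\,y$ transforms $-\hbar^2\Delta+U$ into $\hbar\omega(-\Delta+U_1)$ with $\|U_1''\|_{L^\infty}\leq1$. Let $U_2$ be the convolution of $U_1$ with a fixed even test function of integral $1$. Then $U_1-U_2$, and each derivative of $U_2$ of order at least $2$, is bounded independently of $U$. Now apply Theorem \ref{tame} to $\tilde p=4\pi^2|\eta|^2+U_2(y)$ and undo the substitution.
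\end{proof}

\begin{remark}
Let $n\geq2$ and assume that $\{U<E+1\}$ is bounded. The volume in \eqref{schr} is a constant times $\int(E-U)_+^{n/2}dx$, which is Lipschitz near the given $E$. We thus obtain the remainder $O(\hbar^{1-n})$ for $\mathcal C^{1,1}$ potentials, with no condition on the critical points. For $n\geq3$, this particular consequence is known under weaker regularity assumptions \cite{Mik}.
\end{remark}

\appendix

\section{Proofs of the lemmas in Subsection \ref{technical}}\label{appA}

\begin{proof}[Proof of Lemma \ref{mean}]
Let $\Gamma_X$ be the geometric mean of $g_X$ and $g_X^\sigma$. In suitable symplectic coordinates, $g_X=\sum_jh_j(dx_j^2+d\xi_j^2)$ with $\max_jh_j=h(X)$. There $\Gamma_X$ is the Euclidean metric. Hence $\Gamma=\Gamma^\sigma$ and $g\leq h\Gamma$. The geometric mean is monotone and homogeneous. So a bound $(g_X/g_Y)^{\pm1}\leq t$ implies the same bound for $\Gamma$ and for $h$. Together with $g\leq h\Gamma$, this gives \eqref{scale} for $\Lambda=1/h$.

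To verify temperance, put $R:=1+|Y-X|_X$. Write $Y-X=T_1+T_2$, where $T_1$ contains the components for which $h_j\leq r_0^2/R^2$. Then $g_X(T_1)\leq r_0^2$ and $g_X^\sigma(T_2)\leq R^4/r_0^2$. Slow variation between $X$ and $X+T_1$, followed by temperance between $X+T_1$ and $Y$, gives $(g_X/g_Y)^{\pm1}\lesssim R^{4N_0}$. The same bound then holds for $\Gamma$. Finally, $p\in S(1/h,g)$ implies $|p|_k\lesssim h^{k/2-1}$, so $p$ is tame.
\end{proof}

\begin{proof}[Proof of Lemma \ref{OX}]
Temperance gives $(|T|_Y/|T|_X)^{\pm1}\lesssim(1+|Y-X|_X)^{N_0}$, and likewise with $X$ and $Y$ exchanged. This proves the second statement in $(i)$. It also gives
$$
m_X(Y')\leq1+|Y-X|_{Y'}+|Y'-Y|_{Y'}\lesssim(1+|Y'-Y|_Y)^{N_0+1}m_X(Y).
$$
This inequality, and the one with $Y$ and $Y'$ exchanged, show that $m_X$ is uniformly admissible.

For $Z$ on the segment from $X$ to $Y$, both $(\Gamma_Z/\Gamma_X)^{\pm1}$ and $m_X(Z)$ are bounded by a constant times a power of $m_X(Y)$. So $(ii)$ follows from Taylor's formula. Finally, $a=O_X(\tau)$ means that $\tau^{-1}a$ is bounded in $S(m_X^N,\Gamma)$, and $m_X(X)=1$. Thus $(iii)$ follows from facts $(a)$ and $(b)$.
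\end{proof}

\begin{proof}[Proof of Lemma \ref{garding}]
By \eqref{scale}, $0\leq d(X+T)\leq d(X)+d'(X)T+C|T|_X^2$ whenever $|T|_X\leq r_0\Lambda(X)^{1/2}$. Since $|d|_1\lesssim\Lambda^{1/2}$, we may take for $T$ a small negative multiple of the $\Gamma_X$-gradient of $d$. This gives $|d|_1^2\lesssim d$. By the chain rule, $b:=\sqrt{1+d}$ then satisfies $|b|_k\lesssim1$ for $k\geq1$. Hence $b-b(X)=O_X(1)$ for every $X$.

The symbol $r:=b\#b-b^2$ does not change when a constant is subtracted from $b$. So $r=O_X(1)$ for every $X$. Evaluating at $X$, we see that $r\in S(1,\Gamma)$. Therefore $1+d^w=(b^w)^2-r^w\geq-C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bounded}]
Let $p(X)\leq E$. By Taylor's formula, $p<E+C$ on the half of the ball $\{|Y-X|_X\leq r_0\}$ where $p'(X)(Y-X)\leq0$. The volume of this ball is a positive constant. By slow variation, the ball leaves every compact set as $X\to\infty$. This proves $(i)$.

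For $(ii)$, let $\psi_X:=\Omega_X\chi$, where $\chi$ is the standard Gaussian. Then $W(\psi_X,\psi_X)(Y)=2^ne^{-2\pi|Y-X|_X^2}$. By \eqref{taylor}, $|(p^w\psi_X,\psi_X)-p(X)|\leq C-1$ for a suitable $C$. For $u\in\SSS$, Moyal's identity gives
$$
|(u,\psi_X)|^2=\int W(u,u)\,W(\psi_X,\psi_X)\,dY.
$$
By temperance and dominated convergence, this tends to $0$ as $X\to\infty$. If $\{p\leq E-C\}$ is unbounded, we can therefore choose inductively vectors $\psi_1,\psi_2,\ldots$ from this family such that
$$
((p^w-E)\psi_j,\psi_j)\leq-1,\qquad|((p^w-E)\psi_i,\psi_j)|\leq4^{-i-j}\quad\text{for }i<j.
$$
All finite sections of this matrix are negative definite, so $\NN(p^w-E)=\infty$.
\end{proof}

\section{Proof of Lemma \ref{propagation}}\label{appB}

The operator $\tilde q^w$ is the sum of the quantisation of a real linear form and of a symmetric operator which maps $L^2$ continuously into $\SSS$. Hence it is essentially self-adjoint and, by Duhamel's formula, $t\mapsto U(t)u$ is differentiable with values in $\SSS$. Put $w(t):=\pi(X_t)^{-1}U(t)u$. Hamilton's equations give
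$$
\partial_tw=-2\pi i\,(r_t^w+c_t)w,\qquad r_t(Y):=\tilde q(X_t+Y)-\tilde q(X_t)-\tilde q'(X_t)Y,
$$
where $c_t$ is real.

Let $P$ be a product of $l\leq k$ of the operators $x_j^w$, $\xi_j^w$. The commutator of one of these with $r_t^w$ is the quantisation of a constant multiple of a first derivative of $r_t$. Therefore $[P,r_t^w]$ is a linear combination of terms $(\partial^\alpha r_t)^wP'$, where $|\alpha|\geq1$ and $P'$ is a product of $l-|\alpha|$ factors.

If $|\alpha|\geq2$, then $(\partial^\alpha r_t)^w$ is bounded on $L^2$ by the Calder\'on-Vaillancourt theorem. If $|\alpha|=1$, then
$$
\partial^\alpha r_t(Y)=\sum_iY_i\,b_i(Y),\qquad b_i(Y):=\int_0^1(\partial_i\partial^\alpha\tilde q)(X_t+sY)\,ds,
$$
and all derivatives of $b_i$ are uniformly bounded. Thus $(\partial^\alpha r_t)^w$ is the sum of $\sum_ib_i^wY_i^w$ and a uniformly bounded operator. It follows that $\|[P,r_t^w]w\|_{L^2}\lesssim\|w\|_{(k)}$. Since $r_t^w+c_t$ is symmetric, we obtain
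$$
\Big|\frac d{dt}\|w(t)\|_{(k)}^2\Big|\lesssim\|w(t)\|_{(k)}^2,
$$
and Gronwall's inequality completes the proof.\qed

\end{document}
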